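\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\Cc}{\mathcal C}
\newcommand{\G}{\mathcal G}
\newcommand{\Hh}{\mathcal H}
\newcommand{\db}{\bar\partial}
\newcommand{\Dt}{\widetilde D}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem{lemma}{Lemma}

\title[The corona theorem for champagne and Cantor domains]
{The corona theorem for champagne domains and complements of Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Corona problem, champagne domains, uniformly disconnected sets}
\subjclass{30H80, 30H05, 30C85}

\begin{document}
\begin{abstract}
We prove the corona theorem for two classes of infinitely connected plane
domains: (I) champagne subdomains of the disk with separated bubbles, with no
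condition on the decay of the radii, and (II) complements of uniformly
disconnected compact sets, possibly with bubbles added. The second class
contains the complement of every self-similar square Cantor set.
\end{abstract}
\maketitle

\section{Introduction}

We prove two corona theorems for plane domains with infinitely many holes. The
first concerns the champagne domains whose harmonic measure was studied by
Ortega-Cerd\`a and Seip \cite{OS}. The second, which is the main result, allows
the holes to cluster at every scale.

Let $\Omega$ be a domain in the Riemann sphere. By \emph{corona data} we mean
an analytic map $f=(f_1,\dots,f_N)$ on $\Omega$ with
\[
|f(z)|\le1,\qquad \max_j|f_j(z)|\ge\delta>0 .
\]
The \emph{corona theorem holds} for $\Omega$ if for all such data there is a
bounded analytic map $g$ with $f\cdot g=\sum f_jg_j=1$. Carleson \cite{Car}
proved it for the unit disk $\D$. It fails for some Riemann surfaces, by an
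example of Cole (see \cite{Gam78}), and it is a long-standing question whether it
holds for every plane domain. Behrens \cite{Beh} showed that if there is a plane
counterexample, then there is one obtained from $\D$ by removing disjoint closed
disks.

Put $\rho(z,\zeta)=|z-\zeta|/|1-\bar\zeta z|$ and
$D(z,r)=\{\zeta:\rho(z,\zeta)\le r\}$. The champagne domains of \cite{OS} are
\begin{equation}\label{champagne}
\Omega=\D\setminus\bigcup_{\lambda\in\Lambda}D(\lambda,r_\lambda),
\end{equation}
with $\Lambda$ separated in the metric $\rho$. We consider two questions.
\begin{itemize}
\item[(I)] Does the corona theorem hold for \eqref{champagne}, however slowly the
radii decay?
\item[(II)] Does it hold when the holes are nested as in a plane Cantor set, for
instance for the complement of the product of two middle-thirds sets?
\end{itemize}

Behrens answered (I) when the bubbles are hyperbolically rare, which here
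amounts to $\sum r_\lambda<\infty$; see also \cite{Dee,Nar}. For the radial
profiles considered in \cite{OS}, this covers all cases in which the unit circle
has positive harmonic measure, but not, for example, bubbles of constant radius.
Theorem~\ref{thm1} below needs no summability.

As for (II), Garnett and Jones \cite{GJ} proved the corona theorem when the
complement of $\Omega$ lies on a line. There are extensions to smooth curves
\cite{Moo} and to homogeneous subsets of Lipschitz graphs \cite{New}. Jones and
Marshall \cite{JM} treated domains in which the critical points of Green's
function form an interpolating sequence. The result closest to ours is due to
Handy \cite{Han}. He considered $E=E_0\times E_0$, where $E_0$ is built by
removing at stage $j$ the middle proportion $\varepsilon_j$ of each interval, and
proved the corona theorem for the complement of $E$ when
$\varepsilon_j=o(1/\log\log j)$. To our knowledge, the case of constant
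$\varepsilon_j$ has been open whenever $E$ has positive analytic capacity.
Theorem~\ref{thm2} covers all sequences with $\inf\varepsilon_j>0$ and, more
generally, all uniformly disconnected sets. We do not settle the problem for
arbitrary plane domains.

Both proofs are by duality, and estimate all measures that annihilate the
analytic functions. For (I), we adapt Wolff's integration by parts (see
\cite{Gar}). For (II), Green's formula is replaced by a martingale of moment
matrices measured in the trace norm. We combine it with a stopping time argument
of Carleson's type and a dimension count. The use of Gram determinants to find
good scales comes from work on harmonic functions of polynomial growth
\cite{CM,Kle}.

Throughout, $A\lesssim B$ means $A\le CB$, where $C$ depends only on $N$,
$\delta$ and the constants describing the domain. Area measure is denoted by
$dA$, and $\Cc\nu(z)=\pi^{-1}\int(z-\zeta)^{-1}d\nu(\zeta)$, so that
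$\db\,\Cc\nu=\nu$.

\section{Champagne subdomains of the disk}

\begin{theorem}\label{thm1}
Suppose that the disks $D(\lambda,s)$, $\lambda\in\Lambda$, are pairwise disjoint
and that $r_\lambda\le r<s<1$. Then the corona theorem holds for the domain
\eqref{champagne}, with a bound depending only on $r$, $s$, $N$ and $\delta$.
\end{theorem}

Near a single hole, we use Gamelin's quantitative form of Carleson's theorem
\cite{Gam70}.

\begin{theoremA}
The corona theorem holds for every domain in the sphere whose complement has at
most $m$ components, with a bound depending only on $m$, $N$ and $\delta$.
\end{theoremA}

We first set up the duality, which serves for both theorems. Let
$K\subset\Omega$ be compact, with $\infty\notin\partial K$. Let $A(K)$ be the
space of functions analytic near $K$, with the supremum norm on $\partial K$. Let
$\alpha$ be a measure on $\partial K$ such that the norms of the functionals
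$f_j\alpha$ on $A(K)$ have sum at most $1$. It suffices to prove
$|\int d\alpha|\le C$ for all such $\alpha$ and all $K$ in an exhaustion of
$\Omega$. Indeed, by the Hahn--Banach theorem, $1$ is then in the closure of
$\{f\cdot g:g_j\in A(K),\ |g_j|\le C\}$, and normal families give a solution.

Write $f_j\alpha=\mu_j+\nu_j$ with measures on $\partial K$ such that
$\sum\|\mu_j\|\le1$ and $\nu_j$ annihilates $A(K)$. The function
$\eta_j=\Cc\nu_j$ vanishes off $K$, is analytic in the interior of $K$, and is
$O(|z|^{-2})$ at infinity. Set
\[
G_{jk}=f_k\eta_j-f_j\eta_k .
\]
Then $\db G_{jk}=f_j\mu_k-f_k\mu_j$ has norm at most $1$. Moreover,
\begin{equation}\label{syz}
\eta\cdot u=\sum_{j,k}G_{jk}u_jg_k\qquad\text{whenever } f\cdot u=0,\ f\cdot g=1 .
\end{equation}
If $g$ is smooth near $K$, analytic near $\infty$ in case $\infty\in K$, and
$f\cdot g=1$, then $\int d\alpha=\int g\cdot d\mu-\int\eta\cdot\db g\,dA$. So our
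task is to find one such $g$, which may depend on $\alpha$, with
\begin{equation}\label{goal}
|g|\lesssim1,\qquad \Big|\int\eta\cdot\db g\,dA\Big|\lesssim1 .
\end{equation}
We put $\Phi(w)=\bar w/|w|^2$, so that $f\cdot\Phi(f)=1$.

\begin{proof}[Proof of Theorem \ref{thm1}]
Fix $r<s_0<\dots<s_4<s$ and write $y=1-|z|^2$. For small $\tau$, let $K$ be the
disk $|z|\le1-\tau$ with the interiors of the disks $D(\lambda,r_\lambda+\tau)$
removed. Let $H$ be the vector with entries $G_{jk}$ and $G_{jk}f_l$. Then
$|H|\lesssim|G|$ and $\|\db H\|\lesssim1$.

We need two estimates for $H$. For fixed $C$ and $|z|>1-C\tau$, we have
$H(z)=H(z)-H((1+4C\tau)z)$, which is at most a constant times
$\tau\int|z-\zeta|^{-1}(\tau+|z-\zeta|)^{-1}d|\db H|(\zeta)$ in modulus. Hence
\begin{equation}\label{band}
\int_{|z|>1-C\tau}|H|\,dA\lesssim\tau .
\end{equation}
Next let $\Omega_0=\{|z|<1-2\tau\}\setminus\bigcup D(\lambda,s_0)$. Let $H^\sharp$
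be the invariant convolution of $H$ with a smooth radial kernel of mass $1$ and
small fixed support. It has compact support in $\D$ and equals $H$ on $\Omega_0$.
The convolution commutes with $y^2\Delta$ (compare \cite[Section 4]{OS}), so
writing $\Delta H=4\partial\db H$ and integrating by parts gives
$\int y|\Delta H^\sharp|\,dA\lesssim1$. We have
$\Delta|H^\sharp|\ge-|\Delta H^\sharp|$ in $\D$ and $\Delta|H|\ge|H'|^2/|H|$ in
$\Omega_0$. Since $\int y\,\Delta|H^\sharp|=-4\int|H^\sharp|$, it follows that
\begin{equation}\label{LP1}
\int_{\Omega_0}\Big(y\frac{|H'|^2}{|H|}+|H|\Big)dA\lesssim1 .
\end{equation}

We now define $g$. For each $\lambda$, consider the annuli
\[
T_\lambda=\{s_2\le\rho(\cdot,\lambda)\le s_3\},\quad
A_\lambda=\{s_1\le\rho(\cdot,\lambda)\le s_4\},\quad
A_\lambda^*=\{s_0<\rho(\cdot,\lambda)<s\}.
\]
Pick $a\in A_\lambda$ and put $p=f(a)$. The affine map
$\Gamma(w)=\Phi(p)+\partial\Phi(p)(w-p)$ satisfies
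$1-w\cdot\Gamma(w)=O(|w-p|^2)$. Theorem A gives a bounded solution
$\gamma_\lambda$ in the part of $\Omega$ inside $D(\lambda,s)$, and
\[
g_\lambda=\Gamma(f)+(1-f\cdot\Gamma(f))\gamma_\lambda
\]
is another. Let $g=\Phi(f)+\sum\chi_\lambda(g_\lambda-\Phi(f))$, where the cutoff
$\chi_\lambda$ is $1$ on $D(\lambda,s_2)$, vanishes off $D(\lambda,s_3)$, and has
$k$th derivatives $O(y^{-k})$.

By \eqref{syz}, $\eta\cdot\db g=G\psi$, where $\psi_{jk}=g_k\db g_j$ and summation
is understood. Note that $\psi=0$ in $D(\lambda,s_2)$. Let $\xi$ be a smooth
cutoff which is $1$ for $|z|\le1-3\tau$ and $0$ for $|z|\ge1-2\tau$. By
\eqref{band} and an integration by parts,
\[
\int G\psi\,dA=\int y\big(2\xi G\psi+z\,\partial(\xi G\psi)\big)dA+O(1).
\]
By \eqref{band} and Cauchy's estimates, any band $|z|>1-C\tau$ contributes $O(1)$
to the last integral. Off the disks $D(\lambda,s_3)$, we have $|\psi|\lesssim|f'|$
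and $|\partial\psi|\lesssim|f'|^2$, while $|G'|+|G||f'|\lesssim|H'|$. That part is
therefore controlled by \eqref{LP1}.

It remains to treat the $T_\lambda$ with $A_\lambda^*\subset\{|z|<1-3\tau\}$. Put
\[
S=\sup_{A_\lambda}|H|,\qquad \epsilon=S^{-1}\diam H(A_\lambda),\qquad
t_\lambda=|\db H|(D(\lambda,s_0)).
\]
Then $\diam f(A_\lambda)\lesssim\epsilon$. We claim that
\begin{equation}\label{collar}
S\epsilon^2\lesssim\int_{A_\lambda^*}\frac{|H'|^2}{|H|}\,dA .
\end{equation}
If $|H|\le4S$ on a fixed intermediate annulus, this follows from Cauchy's
estimates. Otherwise the subharmonic function $(|H|^{1/2}-S^{1/2})_+$ vanishes on
$A_\lambda$ and exceeds $S^{1/2}$ somewhere in that annulus. Then
\eqref{collar} follows from the sub-mean value and Poincar\'e inequalities.

On $T_\lambda$, we have $|\psi|\lesssim\epsilon/y$ and
$|G'|\lesssim S\epsilon/y$. By Taylor's formula, $\partial\psi$ is, up to
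$O(\epsilon^2/y^2)$, a combination with bounded constant coefficients of the
components of $\partial\db[\chi_\lambda\overline{(f-p)}]$. Hence, up to
$O(yS\epsilon^2+y^2S\epsilon)$, the contribution of $T_\lambda$ is at most a
constant times
\[
|G(a)|\,\Big|\int_{T_\lambda}yz\,\partial\db
\big[\chi_\lambda\overline{(f-p)}\big]dA\Big| .
\]
Let $f=f^++f^-$ be the Laurent decomposition in $A_\lambda$, with $f^-$ vanishing
at $\infty$. The part $f^+-p$ extends across the bubble, and two integrations by
parts show that it contributes $O(y^2S\epsilon)$. For the other part, we use
\[
G(a)f_l^-=(Gf_l)^--p_lG^--\big[(G-G(a))(f_l-p_l)\big]^- .
\]
Near $T_\lambda$, the right-hand side is $O(t_\lambda/y+S\epsilon^2)$. Altogether,
$T_\lambda$ contributes $O(yS\epsilon^2+y^3S+t_\lambda)$. The sum over $\lambda$
is bounded, by \eqref{collar} and \eqref{LP1}. This proves \eqref{goal}.
\end{proof}

\section{Holes at all scales}\label{cells}

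For a compact set $E\subset\C$, write $E(t)=\{z:\dist(z,E)<t\}$. The set is
\emph{uniformly disconnected} \cite{DS} if, for some $L\ge2$ and all $t>0$, every
component of $E(t)$ has diameter at most $Lt$. We also allow bubbles.

\begin{theorem}\label{thm2}
Let $E\subset\C$ be compact and $L\ge2$. Suppose that for every $t>0$, each
component of $E(t)$ either has diameter at most $Lt$ or meets $E$ in a closed
disk. Then the corona theorem holds for $\Omega=\widehat\C\setminus E$, with a
bound depending only on $L$, $N$ and $\delta$.
\end{theorem}

No regularity or capacity condition is imposed on $E$. The square Cantor sets
with $\inf\varepsilon_j>0$ are uniformly disconnected, and so are their compact
subsets. For constant $\varepsilon_j<1/2$, these Cantor sets have dimension
greater than $1$, so $\Omega$ carries nonconstant bounded analytic functions.

We organize $\Omega$ as a tree. By Carleson's theorem, we may assume that $E$ is
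not a disk. Put $\kappa=1/(20L)$. A \emph{cell} of generation $j$ is a component
$Q$ of $E(\kappa^j)$. We write $\ell_Q=\kappa^j$, fix a point $z_Q\in E\cap Q$,
and denote the parent of $Q$ by $\hat Q$.

The tree starts from a \emph{root} containing $E$, with $\ell_Q$ so large that
$f$ varies by at most $\delta/10$ off $E(\kappa\ell_Q/2)$. Fix a large integer
$j_0$. A cell is a \emph{leaf} if it has generation $j_0$ or meets $E$ in a
closed disk, and leaves are not subdivided. The other cells are \emph{inner}. An
inner cell has diameter at most $L\ell_Q$ and at most $b=b(L)$ children. Every
cell has diameter $\lesssim\ell_Q$. Our exhaustion is
\[
K=\widehat\C\setminus E(\kappa^{j_0}/4).
\]

Choose $\chi_Q\in C_c^\infty(Q)$, equal to $1$ on $Q\cap E(\ell_Q/2)$, with
$0\le\chi_Q\le1$ and $|\nabla\chi_Q|\lesssim1/\ell_Q$. For inner $Q$, put
\[
R_Q=\overline Q\setminus E(\kappa\ell_Q/2).
\]
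This set contains the supports of $\db\chi_Q$ and of $\db\chi_{Q'}$ for all
children $Q'$ of $Q$.

We record a connectivity property. \emph{Two points $a,a'$ at distance at least
$t$ from $E$ lie on a continuum of diameter $\lesssim t+|a-a'|$ whose distance to
$E$ is at least $t/(2L)$.} To see this, fill in the holes of the components of
$E(t/(2L))$. The maximal sets so obtained are disjoint and have connected
boundaries. Each is a disk or has diameter at most $t/2$, and none contains $a$
or $a'$. Follow the segment from $a$ to $a'$ and go around each of these sets
along its boundary, taking the shorter arc in the case of a disk.

\section{Oscillation of bounded analytic functions}

In this section, $\nu$ is a measure on $\partial K$ such that $F=\Cc\nu$ vanishes
off $K$, and $h$ is a nonconstant analytic function on $\Omega$ with $|h|\le1$.
Thus $\db(FP(h))=P(h)\nu$ for every polynomial $P$. For inner $Q$, set
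\[
m_Q=\ell_Q\sup_{R_Q}|F|,\qquad o_Q=\diam h(R_Q).
\]
The following estimate takes the place of \eqref{LP1}.

\begin{theorem}\label{thm3}
There is a positive integer $\beta=\beta(L)$ such that
\[
\sum_{Q\text{ inner}}m_Q\,o_Q^{\beta}\le C(L)\|\nu\| .
\]
\end{theorem}

Let $\mathcal P$ be the space of polynomials of degree less than $n$, with the
monomials as an orthonormal basis. The integer $n$ will be chosen in terms of
$L$. Until then, implied constants depend only on $L$.

\begin{lemma}\label{remez}
Let $Q$ be inner with $o_Q\ge e^{-k}$, $k\ge1$, and let $S$ be its $i$th
ancestor, $i\ge0$. Suppose that $S$ is not the root. If $P$ is a polynomial of
degree less than $2n$ whose coefficient vector has norm $1$, then
\[
m_S\le\exp(C_nkB^i)\,\frac1{\ell_{\hat S}}\int_{\hat S}|FP(h)|\,dA .
\]
Here $B$ depends only on $L$, and $C_n$ only on $L$ and $n$.
\end{lemma}

\begin{proof}
Join two points of $R_Q$ at which $h$ differs by $o_Q$ by a continuum as in
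Section~\ref{cells}. Its image under $h$ contains $2n$ points at mutual distance
at least $o_Q/(2n)$. By Lagrange interpolation, the nonnegative superharmonic
function $u=\log(\sqrt{2n}/|P(h)|)$ is at most $C_nk$ at some point of the
continuum.

The mean of $u$ over a disk whose triple lies in $\Omega$ is at most four times
its infimum over that disk. By the connectivity property, we can pass between
any two points of $R_Q$, and hence from each cell to its parent, by a bounded
chain of such disks. So for $z\in R_S$, the mean of $u$ over the disk $U$ with
center $z$ and radius $\kappa\ell_S/8$ is at most $C_nkB^i$. This disk lies in
$\hat S$ and in the interior of $K$. Now $\log|F(z)|$ is at most the mean of
$\log|F|=\log|FP(h)|+u-\log\sqrt{2n}$ over $U$, and Jensen's inequality finishes
the proof.
\end{proof}

To each cell, we attach the symmetric bilinear form
\begin{equation}\label{moment}
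M_Q(p,q)=\int_Qp(h)q(h)\,d\nu=-\int Fp(h)q(h)\,\db\chi_Q\,dA,
\qquad p,q\in\mathcal P .
\end{equation}
Let $\|M\|_1$ be the trace norm of the matrix of such a form $M$, and let
$|M|(p)$ be the Hermitian form of $(M^*M)^{1/2}$. By Takagi's factorization, $M$
is diagonal with nonnegative entries in some orthonormal basis. Consequently,
\begin{equation}\label{CS}
|M(p,q)|^2\le|M|(p)\,|M|(q).
\end{equation}
Also, complex conjugation $J$ of the coordinates in that basis is an isometry
with
\begin{equation}\label{takagi}
|M|(p)=|M|(Jp)=M(p,Jp).
\end{equation}

For inner $Q$, let $D_Q=\sum\|M_{Q'}\|_1-\|M_Q\|_1\ge0$, the sum being over the
children of $Q$. At the root, we add $n\|\nu\|$ to this number. For a leaf, let
$D_Q=n|\nu|(Q)$. Put
\[
\Dt_Q=\sum_{Q'\subseteq Q}(\ell_{Q'}/\ell_Q)^{1/6}D_{Q'} .
\]
The sum of the $D_Q$ telescopes, so
\begin{equation}\label{sumD}
\sum_Q\Dt_Q\lesssim n\|\nu\| .
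\end{equation}
In inequalities between Hermitian forms, a number $c$ stands for $c\|p\|^2$.

\begin{lemma}\label{trace}
If $\mathcal A$ is a family of disjoint cells contained in $Q$, then
\[
\sum_{Q'\in\mathcal A}|M_{Q'}|\le2|M_Q|+2\sum D_{Q''},
\]
where the last sum is over the strict ancestors $Q''\subseteq Q$ of the members
of $\mathcal A$.
\end{lemma}

\begin{proof}
Add to $\mathcal A$ those children of these ancestors that are not themselves
among the ancestors. We obtain matrices $M_i$ with $\sum M_i=M=M_Q$ and
$D:=\sum\|M_i\|_1-\|M\|_1\le\sum D_{Q''}$. Write $M=U|M|$ and $M_i=U_iY_i^2$, with
$U,U_i$ unitary and $Y_i=|M_i|^{1/2}$. The matrices $Z_i=U^*U_iY_i-Y_i$ satisfy
\[
\sum\operatorname{tr}Z_i^*Z_i=2D,\qquad |M|=\sum(Y_i+Z_i)Y_i .
\]
Hence $\sum\|Y_ip\|^2\le|M|(p)+\frac12\sum\|Y_ip\|^2+D\|p\|^2$.
\end{proof}

The essential point in the next lemma is that the exponent of $r$ is less
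than~$1$.

\begin{lemma}\label{cauchy}
Let $Q$ be inner. Let $\Hh$ be a positive definite Hermitian form on a subspace
$V\subset\mathcal P$, with $\Hh\ge|M_Q|+\Dt_Q$ on $V$, and let $e_1,\dots,e_r$ be
an $\Hh$-orthonormal basis of $V$. Then the matrix
$Z(z)=\big(\Cc[e_a(h)e_c(h)\nu|_Q](z)\big)_{a,c}$ satisfies, in the operator
norm,
\[
\frac1{\ell_Q}\int_Q\|Z\|\,dA\lesssim r^{2/3}.
\]
\end{lemma}

\begin{proof}
Put $k_Q(z)=(z-z_Q)^{-1}$, and for $Q'\subsetneq Q$ put
$k_{Q'}(z)=(z-z_{Q'})^{-1}-(z-z_{\hat Q'})^{-1}$. The norm of $k_{Q'}$ in
$L^{3/2}(Q)$ is $\lesssim\ell_{Q'}^{1/3}$. With matrices taken in the basis
$(e_a)$,
\[
\pi Z=\sum_{Q'\subseteq Q}k_{Q'}M_{Q'}+\sum_{\text{leaves }Q'\subset Q}\int_{Q'}
\Big(\frac1{z-\zeta}-\frac1{z-z_{Q'}}\Big)\big(e_a(h)e_c(h)\big)_{a,c}\,d\nu(\zeta).
\]
The matrix in the last integral has norm $\sum|e_a(h)|^2\le n/\Dt_Q$. So the
second sum has norm $\lesssim\ell_Q^{1/3}$ in $L^{3/2}(Q)$, by the definition of
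$\Dt_Q$.

Consider the cells $Q'$ lying $j$ generations below $Q$. By Lemma~\ref{trace},
$\sum|M_{Q'}|\le c_j\Hh$ on $V$, where $c_j=2\kappa^{-j/6}$. By \eqref{CS}, this
gives $\|\sum t_{Q'}M_{Q'}\|\le c_j\max|t_{Q'}|$ for any scalars $t_{Q'}$. Also
$\|M_{Q'}\|\le w_{Q'}:=\sum_a|M_{Q'}|(e_a)$, and $\sum w_{Q'}\le c_jr$. Separating
the terms with $|t_{Q'}|\le x$ from the others and optimizing in $x$, we get
\[
\Big\|\sum t_{Q'}M_{Q'}\Big\|\le\inf_{x>0}
\Big(c_jx+x^{-1/2}\sum|t_{Q'}|^{3/2}w_{Q'}\Big)
\le2c_j^{1/3}\Big(\sum|t_{Q'}|^{3/2}w_{Q'}\Big)^{2/3}.
\]
Taking $t_{Q'}=k_{Q'}(z)$, we see that this generation has norm
$\lesssim c_j(\kappa^j\ell_Q)^{1/3}r^{2/3}$ in $L^{3/2}(Q)$. Sum over $j$ and
apply H\"older's inequality.
\end{proof}

For inner $Q$, we now introduce the Gram form and the geometric mean of its
eigenvalues:
\[
\G_Q(p)=\frac1{\ell_Q}\int_Q|F||p(h)|^2dA,\qquad \Pi_Q=(\det\G_Q)^{1/n}.
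\]
The form $\G_Q$ is either zero or positive definite. Call an inner cell $T$ a
\emph{top} if it is the root, or if it has an inner child $Q$ with
$\Pi_Q\ge\Pi_T/(2b)$.

\begin{lemma}\label{top}
Suppose $n\ge n_0(L)$. For each top $T$, there is a subspace of $\mathcal P$ of
dimension at least $n/2$ on which $\G_T+|M_T|\lesssim\Dt_T$.
\end{lemma}

\begin{proof}
At the root, $\G_T+|M_T|\lesssim n\|\nu\|$ on all of $\mathcal P$. If $\G_T=0$,
then $M_T=0$. In the remaining case, let $Q$ be a child as in the definition. Put
$\Hh=\G_T+|M_T|+\Dt_T$, and let $(e_a)$ be an $\Hh$-orthonormal basis of
$\mathcal P$. On $Q$, we have
\[
Fe_a(h)e_c(h)=\Cc[e_a(h)e_c(h)\nu|_T]+\Cc[Fe_a(h)e_c(h)\db\chi_T].
\]
The matrix on the left has rank at most one and norm $|F|\sum|e_a(h)|^2$. The
last matrix has norm $\lesssim1/\ell_T$ on $Q$, by the Cauchy--Schwarz inequality
and $\G_T\le\Hh$. Thus Lemma~\ref{cauchy} gives
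\[
\sum_a\G_Q(e_a)\lesssim n^{2/3}.
\]
It follows that $\G_Q\lesssim n^{-1/3}\Hh$ on a subspace of codimension at most
$n/8$.

On the other hand, the eigenvalues of $\kappa\G_Q$ relative to $\G_T$ are at most
$1$, and their product is at least $(\kappa/2b)^n$. So at most $n/8$ of them are
smaller than $(\kappa/2b)^8$. Combining the two facts, for large $n$ we find a
subspace $W$ of codimension at most $n/4$ on which
\begin{equation}\label{small}
\G_T\lesssim n^{-1/3}\big(|M_T|+\Dt_T\big).
\end{equation}
Let $J$ be the conjugation associated with $M_T$. The space $W\cap JW$ has
dimension at least $n/2$. For a unit vector $p$ in it, \eqref{takagi},
\eqref{moment} and \eqref{small} give
\[
|M_T|(p)\lesssim\G_T(p)^{1/2}\G_T(Jp)^{1/2}\lesssim
n^{-1/3}\big(|M_T|(p)+\Dt_T\big).
\]
For large $n$, this forces $|M_T|(p)\le\Dt_T$. Then \eqref{small} bounds
$\G_T(p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
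We first fix the parameters. Let $Q$ be inner and not the root, and let $H$ be
one of the functions $FP(h)$. Put
\[
\operatorname{osc}_QH=\inf_u\frac1{\ell_Q}\int_Q|H-u|\,dA ,
\]
the infimum being over polynomials $u(z)$ of degree at most $d$. On $Q$, we have
\[
H-u=\Cc[\db H|_{\hat Q}]+\Cc[(H-u)\db\chi_{\hat Q}].
\]
The last term is analytic for $|z-z_Q|<\ell_{\hat Q}/2$, while $Q$ lies in
$|z-z_Q|\le\ell_{\hat Q}/20$. Subtracting its Taylor polynomial, we obtain
\begin{equation}\label{osc}
\operatorname{osc}_QH\le\theta\operatorname{osc}_{\hat Q}H+
\frac1{\ell_Q}\int_{\hat Q}\big|\Cc[\db H|_{\hat Q}]\big|\,dA,
\qquad\theta=C(L)5^{-d}.
\end{equation}
Choose $d$ so that $4\theta bB\le1$, and then choose
$n\ge\max(n_0(L),2d+4)$. From now on, constants may depend on $d$ and $n$, which
depend only on $L$.

Since $\chi_QF=\Cc[\nu|_Q]+\Cc[F\db\chi_Q]$ and $\|M_Q\|_1\lesssim m_Q$,
Lemma~\ref{cauchy}, applied with $V$ the constants, gives
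\begin{equation}\label{deep}
\frac1{\ell_Q}\int_Q|F|\,dA\lesssim m_Q+\Dt_Q
\end{equation}
for every inner $Q$.

The \emph{region} of a top $T$ consists of the inner cells for which $T$ is the
smallest top containing them. Let $\Delta_T$ be the sum of $\Dt_Q$ over this
region. By \eqref{sumD}, $\sum_T\Delta_T\lesssim\|\nu\|$. Choose orthonormal
polynomials $q_1,\dots,q_{d+2}$ in the subspace given by Lemma~\ref{top}. For $Q$
in the region, put
\[
X_Q=\max_a\operatorname{osc}_Q\big(Fq_1(h)q_a(h)\big),\qquad
a_Q=\Dt_Q+\sum_a|M_Q|(q_a).
\]
By Lemma~\ref{top}, \eqref{osc} and Lemma~\ref{cauchy},
\begin{equation}\label{rec}
X_T+a_T\lesssim\Dt_T,\qquad X_Q\le\theta X_{\hat Q}+Ca_{\hat Q}\quad(Q\ne T).
\end{equation}
By Lemma~\ref{trace}, $\sum a_Q\lesssim\Delta_T$ over any family of disjoint cells
in the region.

For $t\ge1$, call a cell $S\ne T$ of the region \emph{$t$-critical} if
$\Pi_S\le e^ta_S$. We claim that
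\begin{equation}\label{count}
\sum_{S\ t\text{-critical}}\min(a_S,e^t\Pi_S)\lesssim t\,\Delta_T .
\end{equation}
Let $\mathcal A_0$ consist of the maximal $t$-critical cells, and let
$\mathcal A_j$ consist of the cells of the region lying $j$ generations below
them. Each $\mathcal A_j$ is a disjoint family, so
$\sum_{\mathcal A_j}a_S\lesssim\Delta_T$. None of these cells is a top, so
\[
\sum_{\mathcal A_j}\Pi_S\le2^{-j}\sum_{\mathcal A_0}\Pi_S\lesssim2^{-j}e^t\Delta_T .
\]
Summing $\min(1,2^{-j}e^{2t})$ over $j$ proves \eqref{count}.

Now fix $k\ge1$, and let $Q$ be an inner cell, not the root, with
$o_Q\ge e^{-k}$. Denote its $i$th ancestor by $Q^i$, and consider the region
containing $Q^1$, with top $T$. Whenever $Q^{i+1}$ lies in this region,
\begin{equation}\label{lower}
m_{Q^i}\le\exp(CkB^i)\min\big(\Pi_{Q^{i+1}},X_{Q^{i+1}}\big).
\end{equation}
For $\Pi$, apply Lemma~\ref{remez} to $p^2$, where $p$ is a unit eigenvector for
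the smallest eigenvalue of $\G_{Q^{i+1}}$. For $X$, note that the $d+2$
approximating polynomials in the definition of $X_{Q^{i+1}}$ are linearly
dependent. Hence some unit vector $q$ in the span of the $q_a$ satisfies
\[
\frac1{\ell_{Q^{i+1}}}\int_{Q^{i+1}}|Fq_1(h)q(h)|\,dA\lesssim X_{Q^{i+1}},
\]
and we apply Lemma~\ref{remez} to $q_1q$. In both cases, the product has
coefficient norm bounded below in terms of $n$.

Among the ancestors from $Q^1$ to $T$, choose $Q^i$ to maximize
$(2\theta)^iX_{Q^i}$, and put $x=X_{Q^i}$. By \eqref{lower},
\begin{equation}\label{climb}
m_Q\le e^{Ck}(2\theta)^{i-1}x .
\end{equation}
If $T$ is $Q^i$ or $Q^{i+1}$, then $x\lesssim\Dt_T$ by \eqref{rec}. Otherwise put
$S=Q^{i+1}$. By maximality, $\theta X_S\le x/2$ and $X_{\hat S}\lesssim x$. The
first of these inequalities and \eqref{rec} give $x\lesssim a_S$. By
\eqref{deep}, $x\lesssim m_{Q^i}+\Dt_S$. So either $x\lesssim\Dt_S$, or else
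$\Dt_S\le x\lesssim m_{Q^i}$. In the latter case, \eqref{lower} and \eqref{deep}
yield, with $t=CkB^i$ and $C$ large enough,
\[
x\le e^t\Pi_S,\qquad
\Pi_S\lesssim m_S+\Dt_S\lesssim e^{t/2}x\lesssim e^{t/2}a_S .
\]
Thus $S$ is $t$-critical and $x\lesssim\min(a_S,e^t\Pi_S)$.

For fixed $i$, a given cell is the ancestor $Q^i$ or $Q^{i+1}$ of at most
$2b^{i+1}$ cells $Q$. Summing \eqref{climb} over $Q$, and using \eqref{sumD} and
\eqref{count}, we get
\[
\sum_{o_Q\ge e^{-k}}m_Q\lesssim e^{Ck}\sum_{i\ge1}(2\theta b)^i\,kB^i\,\|\nu\|
\lesssim ke^{Ck}\|\nu\| .
\]
The root can be included, since $m_Q\lesssim\|\nu\|$ there. The theorem follows
with any integer $\beta>C$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

We verify \eqref{goal}. For inner $Q$, we now write
\[
m_Q=\ell_Q\sup_{R_Q}|G|,\qquad o_Q=\diam f(R_Q),\qquad\tau_Q=m_Qo_Q^\beta .
\]
Applying Theorem~\ref{thm3} to each $F=G_{jk}$ and each nonconstant $h=f_l$, we
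obtain
\begin{equation}\label{tau}
\sum_{Q\text{ inner}}\tau_Q\lesssim1 .
\end{equation}
Call an inner cell \emph{good} if $o_Q\le\delta/10$, and \emph{bad} otherwise. By
\eqref{tau}, the sum of $m_Q$ over the bad cells is bounded.

Pick $w_Q\in f(R_Q)$ for each inner $Q$. We define \emph{stopping cells}
inductively. The root is one. If $T$ is one, so are the maximal inner cells
$Q\subset T$ with $|w_Q-w_T|>\delta/4$. For each stopping cell $T$, choose an index
$j(T)$ such that the corresponding coordinate of $w_T$ has modulus at least
$\delta$. Every other inner cell inherits the index of its parent. Then
$|f_{j(Q)}|\ge\delta/2$ on $R_Q$ for every good $Q$.

We first prove a packing estimate for the stopping cells. For any cell $Q$, let
$v_Q$ be the linear map
\[
v_Q(P)=\int_QP(f)\,d(\db G)=-\int G\,P(f)\,\db\chi_Q\,dA
\]
on the polynomials $P(w_1,\dots,w_N)$ of degree less than $2\beta$. Fix a
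Euclidean norm on the space of these maps. We claim that
\begin{equation}\label{pack}
\sum_{Q\text{ stopping}}|v_Q|\lesssim1 .
\end{equation}

Let $\mathcal J(w)$ be the subspace of maps that annihilate all polynomials whose
Taylor expansion at $w$ has no terms of degree less than $\beta$. The second
formula for $v_Q$ shows that $\dist(v_Q,\mathcal J(w_Q))\lesssim\tau_Q$ for inner
$Q$. By Hermite interpolation at two points,
$\mathcal J(w)\cap\mathcal J(w')=\{0\}$ for $w\ne w'$. By compactness, the angle
between these subspaces is bounded below when $|w|,|w'|\le1$ and
$|w-w'|\ge\delta/4$.

Let $T$ be a stopping cell. Let $\mathcal S$ be the family of the next stopping
cells below $T$, and $\mathcal L$ the family of leaves in $T$ not contained in any
of them. Then $v_T=\sum_{\mathcal S\cup\mathcal L}v_Q$. Choose a unit vector
$e\in\mathcal J(w_T)$ with
$\operatorname{Re}\langle v_T,e\rangle\ge|v_T|-C\tau_T$. For $Q\in\mathcal S$, the
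angle bound gives
$\operatorname{Re}\langle v_Q,e\rangle\le(1-c)|v_Q|+C\tau_Q$ with $c>0$. Hence
\[
c\sum_{\mathcal S}|v_Q|\le\sum_{\mathcal S\cup\mathcal L}|v_Q|-|v_T|
+C\Big(\tau_T+\sum_{\mathcal S}\tau_Q\Big).
\]
When we sum over $T$, the first two terms on the right telescope to at most the
sum of $|v_Q|$ over the leaves, which is $\lesssim\|\db G\|\lesssim1$. Together
with \eqref{tau} and the trivial bound at the root, this proves \eqref{pack}.

Next we attach to each cell a local solution $g_Q$. Let
$\mathbf e_1,\dots,\mathbf e_N$ be the standard basis of $\C^N$. For inner cells,
put
\[
g_Q=\mathbf e_{j(Q)}/f_{j(Q)}\quad(Q\text{ good}),\qquad
g_Q=\Phi(f)\quad(Q\text{ bad}).
\]
For a leaf $Q$, Theorem A provides an analytic solution $\gamma_Q$ near $K\cap Q$
with $|\gamma_Q|\lesssim1$. Indeed, if $E\cap Q$ is a disk, then $Q\setminus E$ is
an annulus. Otherwise $Q$ has generation $j_0$, and $K\cap\overline Q$ lies in the
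interior of a union of boundedly many grid squares of side $\ell_Q/20$, all
contained in $\Omega$.

If the parent of the leaf $Q$ is bad, put $g_Q=\gamma_Q$. If it is good, let
$j=j(\hat Q)$, let $w$ be the $j$th coordinate of $w_{\hat Q}$, and put
\begin{equation}\label{leaf}
g_Q=\frac{\mathbf e_j}{f_j}+\Big(1-\frac{f_j}{w}\Big)^{\beta}
\Big(\gamma_Q-\frac{\mathbf e_j}{f_j}\Big).
\end{equation}
The poles cancel, so this is again a bounded analytic solution near $K\cap Q$.

Let $\phi_Q=\chi_Q-\sum\chi_{Q'}$, the sum being over the children of $Q$, with
$\chi_Q$ replaced by $1$ when $Q$ is the root. The $\phi_Q$ form a partition of
unity. Set $g=\sum\phi_Qg_Q$. Then $g$ is smooth near $K$ and analytic near
$\infty$, with $f\cdot g=1$ and $|g|\lesssim1$. Moreover,
\[
\db g=\sum_{Q\ne\text{root}}(g_Q-g_{\hat Q})\,\db\chi_Q
+\sum_{Q\text{ bad}}\phi_Q\,\db g_Q .
\]
Each term $u$ on the right satisfies $f\cdot u=0$, so
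$|\eta\cdot u|\lesssim|G||u|$ by \eqref{syz}. We estimate the integrals of
$\eta\cdot u$ in three groups.

First, a term involving a bad cell $S$, either as $Q$ or as $\hat Q$, is supported
in $R_S$ and is $O(1/\ell_S)$. It contributes $O(m_S)$, and the sum of these
contributions is bounded.

Second, if $Q$ is a leaf with a good parent, then
$|g_Q-g_{\hat Q}|\lesssim o_{\hat Q}^\beta$ on the support of $\db\chi_Q$, by
\eqref{leaf}. The contribution is $O(\tau_{\hat Q})$.

Third, suppose that $Q$ and $\hat Q$ are both good. The term vanishes unless $Q$
is a stopping cell. In that case, with $j=j(Q)$ and $k=j(\hat Q)$, it contributes
\[
\int\frac{G_{jk}}{f_jf_k}\,\db\chi_Q\,dA .
\]
On the support of $\db\chi_Q$, both $|f_j|$ and $|f_k|$ are at least $\delta/2$.
Expanding $1/f_j$ and $1/f_k$ about their values at one point of this support, we
write $1/(f_jf_k)=P(f)+O(o_Q^\beta)$, where $P$ has bounded coefficients and
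degree less than $2\beta$. The contribution is therefore $O(|v_Q|+\tau_Q)$.

By \eqref{tau} and \eqref{pack}, the total is bounded independently of $\alpha$
and $j_0$. This is \eqref{goal}, and Theorem~\ref{thm2} is proved.\qed

\end{document}
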